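\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathbf d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Removing the Simons cone]{Removing the Simons cone, and the anisotropic De Giorgi conjecture in $\R^9$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth uniformly elliptic norms on $\R^8$, arbitrarily $C^1$-close to the Euclidean norm, for which no perimeter minimizer is modelled on a Simons or Lawson cone. Any nonflat global minimizer must instead approximate a non-quadratic area-minimizing cone. No such cone is known in $\R^8$. If none exists, then all minimizers for our norms are smooth, and both the Bernstein theorem and the De Giorgi conjecture with the limiting assumption hold in $\R^9$ for suitable norms, although they fail there in the Euclidean case.
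\end{abstract}
\maketitle

\section{Introduction and Main Results}

We study the range of dimensions in which the De Giorgi conjecture can hold for the anisotropic Allen--Cahn equation
\begin{equation}\label{eq:AC}
 \dv\bigl(F(Du)DF(Du)\bigr)=u^3-u\quad\text{in }\R^N.
\end{equation}
Here $F$ is an \emph{elliptic norm}: a norm which is smooth away from the origin and satisfies $\lambda I\le D^2(F^2/2)\le\Lambda I$ for some $0<\lambda\le\Lambda$. For $F(\xi)=|\xi|$, De Giorgi asked the following.

\smallskip
\noindent\textbf{Conjecture.} If $|u|\le1$ solves \eqref{eq:AC} and $\partial_{x_N}u>0$, then $u$ is one-dimensional, at least if $N\le8$.
\smallskip

The cases $N=2,3$ are due to Ghoussoub--Gui \cite{GG} and Ambrosio--Cabr\'e \cite{AC}. Savin \cite{Sa} treated $N\le8$ for solutions with
\begin{equation}\label{eq:layer}
 \partial_{x_N}u>0,\qquad \lim_{x_N\to\pm\infty}u(x',x_N)=\pm1\quad\text{for every }x'\in\R^{N-1}.
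\end{equation}
The limiting assumption was recently removed in \cite{CFFFS,LLWWWW} for $N=4$ and in \cite{OAI} for $N\le8$. For $N\ge9$ there are the counterexamples of del Pino--Kowalczyk--Wei \cite{dPKW}. They come from the entire minimal graph of Bombieri--De Giorgi--Giusti \cite{BDG}, which in turn comes from the Simons cone in $\R^8$.

For a general norm, area is replaced by the perimeter
\[
 P_F(E;\Omega)=\int_{\Omega\cap\partial^*E}F(\nu)\,d\mathcal H^{N-1}.
\]
Its minimizers are smooth in $\R^3$ \cite{SSA}, and entire $F$-minimal graphs in $\R^4$ are flat \cite{Si77}. Chen--Lan--Liu \cite{CLL} proved the corresponding result for \eqref{eq:AC}--\eqref{eq:layer} in $\R^4$. For some norms there are singular minimizers in $\R^4$ (Morgan \cite{Mo}), and nonflat entire graphs and monotone solutions in $\R^5$ (Mooney--Yang \cite{MY}, Lu--Wang--Wei--Wu \cite{LWWW}). Near the Euclidean norm, the Bernstein theorem persists for $N\le8$ \cite{Si77,CL}.

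In all these results, anisotropy lowers the critical dimension or at best preserves the Euclidean range. We ask whether it can \emph{raise} the critical dimension.

For $p\in\{2,3,4\}$, $q=6-p$ and a $(p+1)$-dimensional subspace $V\subset\R^8$, set
\[
 C_V=\{x\in\R^8:\ q|x_V|^2<p|x_{V^\perp}|^2\}.
\]
These are the area-minimizing quadratic cones of $\R^8$, the Simons and Lawson cones \cite{BDG,La,Simoes}. Let $\cX$ be the set of all nontrivial area-minimizing cones in $\R^8$ with vertex $0$, other than halfspaces and the cones $C_V$. No element of $\cX$ is known, and it is an open problem whether $\cX$ is empty; see \cite{Gap} for recent progress. We measure the distance between sets by
\[
 \dd(E,E')=\int_{E\triangle E'}e^{-|x|}\,dx.
\]
Our main theorem removes all the quadratic cones, in all positions at once.

\begin{theorem}\label{thm:main}
For every $\delta>0$ there is an elliptic norm $F$ on $\R^8$ with
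\[
 \|F-1\|_{C^1(\Sp^7)}<\delta,\qquad D^2F\ge\tfrac12D^2|\cdot|,
\]
which has the following property. If a nontrivial global minimizer $E$ of $P_F$ is not a halfspace, then $\cX\ne\varnothing$ and $\dd(E/r,\cX)<\delta$ for all large $r$.
\end{theorem}

To pass to graphs and to \eqref{eq:AC} we use the next criterion. Part (i) follows the reduction in \cite{Si77}. For $N=4$ the hypothesis always holds, and part (ii) is the theorem of \cite{CLL}.

\begin{theorem}\label{thm:criterion}
Let $N\ge4$ and let $F$ be an elliptic norm on $\R^N$. Suppose that every nontrivial global minimizer of $P_{F(\cdot,0)}$ in $\R^{N-1}$ is a halfspace. Then
\begin{itemize}
\item[(i)] every entire $F$-minimal graph $x_N=f(x')$ is a hyperplane;
\item[(ii)] every $C^2$ solution of \eqref{eq:AC}--\eqref{eq:layer} is one-dimensional.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:nine}
Assume that $\cX=\varnothing$. Then, arbitrarily $C^1$-close to the Euclidean norm, there are
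\begin{itemize}
\item[(i)] elliptic norms on $\R^8$ for which every local perimeter minimizer has smooth boundary;
\item[(ii)] elliptic norms on $\R^9$ for which every entire minimal graph over $\R^8$ is a hyperplane and every $C^2$ solution of \eqref{eq:AC}--\eqref{eq:layer} is one-dimensional.
\end{itemize}
\end{corollary}

Theorems \ref{thm:main} and \ref{thm:criterion} are unconditional. We do not prove that $\cX=\varnothing$, and we have not been able to remove that hypothesis from Corollary \ref{cor:nine}. What we obtain is therefore an alternative: either $\R^8$ contains a new area-minimizing cone, or anisotropy can raise the critical dimension in the regularity, Bernstein and De Giorgi problems.

We outline the proof of Theorem \ref{thm:main}. A small quartic perturbation of the Euclidean norm makes the quadratic cones rotate slowly as the scale increases. This motion is close to a gradient flow, so it ends near one of finitely many cones. We then change the Hessian of the norm across the Gauss images of these cones, so as to make them unstable. Morgan \cite{Mo} and Mooney--Yang \cite{MY} use the same freedom in the opposite direction, to make cones minimizing.

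The difficulty is that lowering the Hessian also moves the exponents of the rotation fields, and new stable cones may then branch off. We use instead a Hessian which is lowered on most of the Gauss image and has tall thin spikes elsewhere. The spikes compensate for the loss at the homogeneity of rotations, but not at the homogeneity which decides stability. They are modelled on the capacitary term of Cioranescu--Murat \cite{CM}. We switch the modification on over a long logarithmic range of angles, so that every blow-up problem is linear.

Section \ref{sec:prelim} recalls the regularity theory, and Section \ref{sec:limits} shows that minimizers are almost conical at large scales. Section \ref{sec:motion} describes the slow motion, and Section \ref{sec:norm} constructs the norm. Sections \ref{sec:subgraphs} and \ref{sec:flat} contain the tools for Theorem \ref{thm:criterion}. The main results are proved in Section \ref{sec:proofs}.

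\section{Preliminary Estimates}\label{sec:prelim}

An \emph{$F$-minimizer} is a set $E\subset\R^N$ which minimizes $P_F$ under all compactly supported changes. We choose representatives with $\partial E=\operatorname{spt}|D\chi_E|$, and call $E$ nontrivial if $\partial E\ne\varnothing$. Let $\cP$ be the set of halfspaces with $0$ on the boundary. Convergence in $\dd$ is convergence in $L^1_{\rm loc}$. We use the following known facts.

\begin{lemma}\label{lem:known}
\begin{itemize}
\item[(i)] Let norms $F_j$ converge to a norm $F$ uniformly on $\Sp^{N-1}$, and let $E_j$ be $F_j$-minimizers. Then $P_{F_j}(E_j;B_r)\le Cr^{N-1}$, and a subsequence converges to an $F$-minimizer. The boundaries converge locally in Hausdorff distance, and the perimeter measures converge weakly.
\item[(ii)] There are $\delta_*,\beta,C>0$, depending only on $N,\lambda,\Lambda$, with the following property. If $F$ is an elliptic norm and $E$ is an $F$-minimizer with $0\in\partial E$ and $\dd(E,\cP)\le\delta_*$, then $\partial E$ is a graph in $B_1$, with $C^{1,\beta}$ norm at most $C$.
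\item[(iii)] For an elliptic norm, the boundary of a minimizer is smooth outside a closed $\mathcal H^{N-3}$-null set.
\end{itemize}
\end{lemma}

Part (i) follows from the usual density estimates, and (iii) is in \cite{SSA}. Part (ii) is Figalli's theorem \cite{Fi}; see also \cite{CL}. It matters below that its constants do not involve third derivatives of $F$. We record two consequences.
\begin{itemize}
\item[(R1)] If $0\in\partial E$ and $\dd(E/r_k,\cP)\le\delta_*$ along some $r_k\to\infty$, then $E$ is a halfspace.
\item[(R2)] If $\lambda,\Lambda$ are independent of $j$, then the boundaries in (i) converge in $C^1$ near regular points of the limit. They converge smoothly there if $F_j\to F$ smoothly.
\end{itemize}

We also need a standard fact about cylinders $\R\times\Gamma$, with $\Gamma$ a closed manifold \cite{LM}.
\begin{itemize}
\item[(R3)] Let $J$ be a second order elliptic operator with smooth coefficients independent of $t\in\R$. If $Jv=0$ has no nonzero solution $e^{i\tau t}\phi(\theta)$ with $\tau\in\R$, then it has no nonzero bounded solution.
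\end{itemize}

\section{Limits of Minimizing Sets}\label{sec:limits}

There is no monotonicity formula for $P_F$. We replace it by an elementary lemma from Conley's theory \cite{Co}.

\begin{lemma}\label{lem:orbit}
Let $Y$ be a compact metric space, and let $T:Y\to Y$ be continuous, with fixed point set $Y_0$. Let $\Theta:Y\to\R$ be continuous, with $\Theta(Ty)>\Theta(y)$ for $y\notin Y_0$ and with $\Theta(Y_0)$ finite. For every $\delta>0$ there is $\kappa>0$ such that each sequence with $\operatorname{dist}(y_{k+1},Ty_k)\le\kappa$ satisfies $\operatorname{dist}(y_k,Y_0)<\delta$ for all large $k$.
\end{lemma}

\begin{proof}
There is $c>0$ such that $\Theta(Ty)\ge\Theta(y)+3c$ whenever $\operatorname{dist}(y,Y_0)\ge\delta$. Choose finitely many levels $m\notin\Theta(Y_0)$ which cut the range of $\Theta$ into intervals shorter than $c$. We have $\Theta\circ T>m$ on the compact set $\{\Theta\ge m\}$. Hence, for small $\kappa$, the inequality $\Theta(y_k)\ge m$ implies $\Theta(y_{k+1})\ge m$. Each step with $\operatorname{dist}(y_k,Y_0)\ge\delta$ raises $\Theta$ by at least $2c$, and so passes a new level. There are only finitely many such steps.
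\end{proof}

Let $\cQ_p=\{C_V:\dim V=p+1\}$. The set of nontrivial area-minimizing cones in $\R^8$ is
\begin{equation}\label{eq:split}
 \cC=\cP\cup\cQ_2\cup\cQ_3\cup\cQ_4\cup\cX.
\end{equation}

\begin{proposition}\label{prop:conical}
For every $\delta>0$ there is $\eps_1>0$ with the following property. Let $F$ be a norm with $|F-1|\le\eps_1$ on $\Sp^7$, and let $E$ be an $F$-minimizer with $0\in\partial E$. Then $\dd(e^{-t}E,\cC)<\delta$ for all large $t$.
\end{proposition}

\begin{proof}
Let $Y$ be the compact set of area minimizers with $0$ on the boundary. Put $TG=e^{-1}G$ and $\Theta(G)=\int_{\partial G}e^{-|x|^2}$. By the Euclidean monotonicity formula, $\Theta(TG)>\Theta(G)$ unless $G\in\cC$. The links of cones in $\cC$ are smooth \cite{Simons}, and they form a compact set in the smooth topology. By the \L ojasiewicz--Simon inequality \cite{Si83}, their area is locally constant. Thus $\Theta(\cC)$ is finite.

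By Lemma \ref{lem:known}(i), each $e^{-k}E$ lies within $o(1)$ of some $y_k\in Y$ as $\eps_1\to0$, uniformly in $E$ and $k$. Dilations by factors in $[e^{-1},1]$ are uniformly equicontinuous for $\dd$. Hence Lemma \ref{lem:orbit} applies to $(y_k)$, and its conclusion extends from integer to real $t$.
\end{proof}

\section{Motion near the Quadratic Cones}\label{sec:motion}

Put $r_1=\sqrt{p/6}$ and $r_2=\sqrt{q/6}$. The link $\Gamma=\Gamma_V$ of $C_V$ consists of the points $\theta=(r_1y,r_2z)$ with $y\in\Sp^p\subset V$ and $z\in\Sp^q\subset V^\perp$. Its normal is $\nu=(r_2y,-r_1z)$, and its principal curvatures are $r_2/r_1$ and $-r_1/r_2$. The eigenvalues of $-\Delta$ on $\Gamma$ are
\[
 6k(k+p-1)/p+6l(l+q-1)/q,\qquad k,l\ge0.
\]
Therefore
\[
 \cK:=\ker(\Delta+12)=\{\phi_M=y\cdot Mz:\ M\in\operatorname{Hom}(V^\perp,V)\}.
\]
The function $\phi_M$ is the normal velocity of $\Gamma$ under the rotation field $Z_M(x)=(Mx_{V^\perp},-M^Tx_V)$. We use this to identify $\cK$ with the tangent space of the Grassmannian at $V$, with the $L^2$ metric. Let $\Pi$ be the $L^2$ projection onto $\cK$.

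The \emph{graph} of a function $v(t,\theta)$ over a cone with smooth link is the hypersurface
\begin{equation}\label{eq:graph}
 e^t\bigl(\cos v\;\theta+\sin v\;\nu(\theta)\bigr).
\end{equation}
For a homogeneous quartic polynomial $Q$, set
\[
 F_1(\xi)=|\xi|^{-3}Q(\xi),\qquad F^\eps=|\cdot|+\eps F_1.
\]
Let $H_F=\operatorname{tr}(D^2F(\nu)\,d\nu)$ denote anisotropic mean curvature. Write $\cM_\eps(v)=-e^tH_{F^\eps}$, evaluated on the graph of $v$. Over $C_V$ we have
\[
 \cM_0'(0)=L:=\partial_t^2+7\partial_t+\Delta+12,\qquad \cM_\eps(0)=-\eps H_{F_1}|_\Gamma.
\]
By separation of variables, $L$ is invertible from $C^{2,1/2}(\R\times\Gamma)$ to $C^{0,1/2}(\R\times\Gamma)$ on functions with $\Pi v=0$. Moreover, solutions of $Lv=0$ with at most linear growth in $t$ are constant elements of $\cK$.

The next lemma is the step for which we have no analogue on a general cone.

\begin{lemma}\label{lem:gradient}
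There is a smooth function $U$ on each of the three Grassmannians with $\nabla U(V)=\Pi H_{F_1}$. For almost every $Q$, all three are Morse functions.
\end{lemma}

\begin{proof}
Fix $M$, and put $f(a,b)=\iint F_1(ay,-bz)\phi_M\,dy\,dz$. The trace of $D^2F_1$ on the tangent space of the first sphere is $a^{-2}\Delta_yF_1+pa^{-1}\partial_aF_1$, and similarly for the second. Since $\Delta_y\phi_M=-p\phi_M$ and $\Delta_z\phi_M=-q\phi_M$, we obtain, at $(a,b)=(\cos\vartheta,\sin\vartheta)=(r_2,r_1)$,
\begin{equation}\label{eq:force}
 \iint H_{F_1}\phi_M
 =6b\Bigl(f_a-\frac fa\Bigr)-6a\Bigl(f_b-\frac fb\Bigr)
 =-6ab\,\partial_\vartheta\Bigl(\frac f{ab}\Bigr).
\end{equation}
Let $I_\vartheta(V)$ be the integral of $F_1$ over $\{\xi\in\Sp^7:|\xi_{V^\perp}|<\sin\vartheta\}$. Under $Z_M$, the boundary of this region has outward velocity $\phi_M$ at $(ay,-bz)$. Hence $dI_\vartheta(\phi_M)=a^pb^qf$. By \eqref{eq:force}, we may take for $U$ a constant multiple of $\partial_\vartheta(a^{-p-1}b^{-q-1}I_\vartheta)$.

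For $Q=|\xi_V|^2\,\xi_V\cdot M'\xi_{V^\perp}$, the expression \eqref{eq:force} is a nonzero multiple of $\langle M,M'\rangle$. Thus $Q\mapsto\nabla U(V)$ is onto for every $V$, and parametric transversality proves the last statement.
\end{proof}

Fix such a $Q$. We call $C_V$ \emph{critical} if $\nabla U(V)=0$. There are finitely many critical cones.

For any $V$ and small $(\eps,\zeta)\in\R\times\cK$, the implicit function theorem gives a unique small function $g_\eps(\zeta)$ on $\Gamma$ such that
\begin{equation}\label{eq:LS}
 \Pi g_\eps(\zeta)=\zeta,\qquad X_\eps(\zeta):=\cM_\eps(g_\eps(\zeta))\in\cK.
\end{equation}
It depends smoothly on $(\eps,\zeta)$. By uniqueness, the graphs of $g_0(\zeta)$ are the rotated links $\Gamma_{V(\zeta)}$. Thus $X_0=0$, and every minimal link near $\Gamma$ is a rotation of $\Gamma$. Together with (R1) and (R2), this shows that the five sets in \eqref{eq:split} are open and closed in $\cC$.

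\begin{proposition}\label{prop:local}
Let $C_V$ be critical. There is $\rho_0>0$ such that, for all small $\eps>0$, the equation $\cM_\eps(v)=0$ has exactly one solution with $\|v\|_{C^{2,1/2}(\R\times\Gamma)}\le\rho_0$. It is independent of $t$, even in $\theta$, and $O(\eps)$ in every $C^k$.

Let $C^\eps$ be the resulting cone. Let $J_\eps$ be the linearization of $\cM_\eps$ for graphs over $C^\eps$, pulled back to $\R\times\Gamma$. Then the coefficients of $J_\eps-L$ are $O(\eps)$ in every $C^k$, and
\begin{equation}\label{eq:S}
 \Pi J_\eps\phi=\eps S\phi+O(\eps^2)|\phi|\qquad(\phi\in\cK),
\end{equation}
where $S=-\operatorname{Hess}U(V)$ is symmetric and invertible.
\end{proposition}

\begin{proof}
Write $X_\eps=\eps Y+O(\eps^2)$ in $C^2$. Differentiate \eqref{eq:LS} in $\eps$ at $0$, and integrate over $\Gamma_{V(\zeta)}$ against a rotation Jacobi field $\phi$ of that link. The term containing $\partial_\eps g_\eps$ drops out, since the Jacobi operator is self-adjoint. We get
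\[
 \int_{\Gamma_{V(\zeta)}}Y(\zeta)\phi=-dU_{V(\zeta)}(\phi).
\]
Hence $Y(0)=0$ and $DY(0)=S$. So $X_\eps$ has a zero $\zeta_\eps=O(\eps)$, and $g_\eps(\zeta_\eps)$ is a solution.

Let $v$ be any solution of norm at most $\rho_0$. Put $\zeta(t)=\Pi v(t,\cdot)$, $w=v-g_\eps(\zeta)$, and
\[
 D=\sup|\zeta-\zeta_\eps|,\qquad z=\|\zeta'\|_{C^{1,1/2}}+\|w\|_{C^{2,1/2}}.
\]
At each $t$, expand $\cM_\eps$ about the stationary function $g_\eps(\zeta(t))$. This gives
\[
 0=X_\eps(\zeta)+\zeta''+7\zeta'+Lw+\mathcal E,\qquad
 \|\mathcal E\|_{C^{0,1/2}}\le C(\rho_0+\eps)z.
\]
We invert $L$ on $w$ and $\partial_t+7$ on $\zeta'$. For small $\rho_0$ and $\eps$ we find $z\le C\eps D$. Consequently $\bar\zeta=\zeta-\zeta_\eps$ satisfies
\[
 |\bar\zeta''+7\bar\zeta'+\eps S\bar\zeta|\le C(\rho_0+\eps)\eps D.
\]
On an eigenspace of $S$, the operator on the left is $(\partial_t-m_1)(\partial_t-m_2)$ with real $m_i$ and $|m_1m_2|\ge c\eps$. Its inverse on bounded functions has norm at most $C/\eps$. Thus $D\le C(\rho_0+\eps)D$, so $D=z=0$. Uniqueness also gives evenness.

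A variation $\phi$ of the graph function at $g_\eps(\zeta_\eps)$ has normal velocity $(1+O(\eps))\phi$ on $C^\eps$. This gives $J_\eps=L+O(\eps)$. Differentiating \eqref{eq:LS} at $\zeta_\eps$ in a unit direction $\phi\in\cK$, we obtain
\[
 J_\eps(\phi+O(\eps))=\eps S\phi+O(\eps^2).
\]
Since $\Pi L$ vanishes on functions of $\theta$, \eqref{eq:S} follows.
\end{proof}

Let $G_s$ denote the flow of $\frac17\nabla U$.

\begin{proposition}\label{prop:slow}
For every $\kappa>0$ there are $\delta,\eps_0>0$ with the following property. Let $0<\eps<\eps_0$, and let $E$ be an $F^\eps$-minimizer with $\dd(e^{-t}E,\cQ_p)\le\delta$ for all $t\in\R$. Then, for some $V$,
\[
 \dd\bigl(e^{-t}E,\,C_{G_{\eps t}V}\bigr)\le\kappa\qquad\text{for }0\le t\le1/\eps.
\]
\end{proposition}

\begin{proof}
Take $\delta_j,\eps_j\to0$ and corresponding minimizers $E_j$. By (R2), on $t$-intervals of any fixed length, $\partial E_j$ is a graph over a cone in $\cQ_p$. The graph functions tend to zero smoothly, uniformly in the position of the interval. By the implicit function theorem there is a smooth curve $V_j(t)$ such that the graph function $v_j^{t_0}$ over $C_{V_j(t_0)}$ satisfies $\Pi v_j^{t_0}(t_0,\cdot)=0$. Put
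\[
 z_j=\sup_{t_0}\|v_j^{t_0}\|_{C^{2,1/2}([t_0-1,t_0+1]\times\Gamma)}\longrightarrow0.
\]
Then $|V_j'|\le Cz_j$. Hence $|v_j^{t_0}(t_0+t,\cdot)|\le C(1+|t|)z_j$ for $t$ in any fixed interval and $j$ large.

Let $t_j$ be arbitrary. By Schauder estimates, a subsequence of $v_j^{t_j}(t_j+\cdot,\cdot)/(z_j+\eps_j)$ converges locally smoothly to a function $v$ of at most linear growth. It satisfies
\[
 Lv=bH_{F_1},\qquad \Pi v(0,\cdot)=0,\qquad b=\lim\frac{\eps_j}{z_j+\eps_j}.
\]
Therefore $v=b\bigl(\frac t7\Pi H_{F_1}+w_0(\theta)\bigr)$, where $\Pi w_0=0$. If $t_j$ almost realizes $z_j$, then $b=0$ is impossible. Thus $z_j\le C\eps_j$. For arbitrary $t_j$, the formula for $v$ and Lemma \ref{lem:gradient} now give
\[
 V_j'=\eps_j\bigl(\tfrac17\nabla U(V_j)+o(1)\bigr)\quad\text{uniformly on }\R.
\]
Gronwall's inequality completes the proof.
\end{proof}

\section{Construction of the Norm}\label{sec:norm}

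Since our norms are even, we identify a cone with its complement in this section. The Gauss map embeds each critical link in $\Sp^7$. The images are distinct connected analytic hypersurfaces, so they meet in null sets. On each critical link $\Gamma$ we can therefore fix an even open set $\Gamma^\circ$ and an even function $h\in C_c^\infty(\Gamma^\circ)$ such that
\[
 0\le h\le2,\qquad \fint_\Gamma h\ge1.9,
\]
and such that $\nu(\overline{\Gamma^\circ})$ misses the other Gauss images. The last property persists for the cones $C^\eps$ when $\eps$ is small.

Fix one critical link, and write
\begin{equation}\label{eq:J}
 J_\eps=\partial_t^2+7\partial_t+\Delta_\eps+12+\eps R,\qquad \Delta_\eps=\dv(B\nabla\,\cdot\,).
\end{equation}
Here $B=I+O(\eps)$ is symmetric and even. The operator $R$ contains no second derivatives in $\theta$ alone, and its coefficients are bounded in $C^1$ uniformly in $\eps$.

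\begin{lemma}\label{lem:spikes}
For each small $\eps>0$ there is an even $\omega\in C^\infty(\Gamma)$ such that $\Delta_\eps\omega$ is supported in $\Gamma^\circ$ and
\[
 1\le\omega\le2,\qquad\Delta_\eps\omega\le2,\qquad\|\omega-1\|_{L^2}\le\eps^2,\qquad
 \fint_\Gamma\frac{\Delta_\eps\omega}{\omega}\ge\frac35.
\]
\end{lemma}

\begin{proof}
Choose even finite sums $m_k$ of positive point masses in $\operatorname{spt}h$, of total mass $\int h$, which converge weakly to $h$. Let $u_k$ be the solution of $\Delta_\eps u_k=h-m_k$ with mean zero. By Green's representation, $u_k\to0$ in $L^1$, and locally uniformly outside $\operatorname{spt}h$. Also, $u_k$ tends to $+\infty$ at each atom. Since $\Delta_\eps u_k\le2$, the local maximum principle gives $-u_k\le C\rho^{-6}\|u_k\|_{L^1}+C\rho^2$ for all small $\rho$. Hence $\min u_k\to0$, and after adding constants we may assume $\min u_k=0$.

Let $T$ be smooth, concave and nondecreasing, with $T(s)=s$ for $s\le\frac12$ and $T(s)=1$ for $s\ge2$. The function $\omega=1+T(u_k)$ is smooth, and
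\[
 \Delta_\eps\omega=T'(u_k)h+T''(u_k)\,B\nabla u_k\cdot\nabla u_k\le2.
\]
The second term is nonpositive, has integral $-\int T'(u_k)h$, and is supported where $\omega\ge\frac32$. Thus
\[
 \fint\frac{\Delta_\eps\omega}\omega\ge\fint T'(u_k)h\Bigl(\frac1\omega-\frac23\Bigr)\longrightarrow\frac13\fint h>\frac35.
\]
All the assertions hold for large $k$.
\end{proof}

For $0\le s\le1$ define
\begin{equation}\label{eq:alpha}
 \omega_s=1+s(\omega-1),\quad \alpha_s=-\frac{\Delta_\eps\omega_s}{6\omega_s},\quad
 J_{\eps,s}=J_\eps+\alpha_s(\partial_t^2+7\partial_t+6).
\end{equation}
Then
\begin{equation}\label{eq:alphabounds}
 \alpha_0=0,\qquad\alpha_s\ge-\frac13,\qquad\fint\alpha_1\le-\frac1{10}.
\end{equation}

\begin{lemma}\label{lem:liouville}
For all small $\eps>0$ and all $s\in[0,1]$, every bounded solution of $J_{\eps,s}v=0$ on $\R\times\Gamma$ vanishes.
\end{lemma}

\begin{proof}
We drop the index $s$. Multiplying $\Delta_\eps\omega\le2$ by $(2-\omega)|\chi|^2$ and integrating by parts gives the first bound in
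\begin{equation}\label{eq:multiplier}
 \int|\nabla\omega|^2|\chi|^2\le C\|\chi\|_{H^1}^2,\qquad
 \int(1+\alpha)\omega^2|\chi|^2\le C\|\chi\|_{H^1}^2.
\end{equation}
The second follows from \eqref{eq:alpha} by another integration by parts. The constant is independent of $\eps$ and $s$.

Suppose that the lemma fails along a sequence $\eps\to0$. By (R3) there are solutions $e^{i\tau t}\omega\psi(\theta)$ with $\tau\in\R$ and $\|\psi\|_{L^2}=1$. By the choice of $\alpha$,
\[
 \omega(\Delta_\eps+6\alpha)(\omega\psi)=\dv(\omega^2B\nabla\psi).
\]
Let $R_\tau$ be $R$ with $\partial_t$ replaced by $i\tau$. For every $\chi\in H^1(\Gamma)$ we obtain
\begin{multline}\label{eq:weak}
 \int\omega^2\bigl(B\nabla\psi\cdot\nabla\bar\chi-12\psi\bar\chi\bigr)\\
 =(7i\tau-\tau^2)\int(1+\alpha)\omega^2\psi\bar\chi+\eps\int R_\tau(\omega\psi)\,\omega\bar\chi.
\end{multline}
Take $\chi=\psi$. By \eqref{eq:multiplier}, the last term is at most $C\eps(1+\tau^2+\|\nabla\psi\|_{L^2}^2)$ in modulus. Since $1+\alpha\ge\frac23$, the real part bounds $\|\nabla\psi\|_{L^2}$ and $\tau$. The imaginary part then gives $|\tau|\le C\eps$.

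Along a subsequence, $\tau/\eps\to\tau_0$, and $\psi\to\psi_0$ weakly in $H^1$ and strongly in $L^2$. Since $\omega$ is bounded and tends to $1$ in $L^2$, \eqref{eq:weak} shows that $\psi_0\in\cK\otimes\mathbb C$. It also shows that
\[
 \int\omega^2B\nabla\psi\cdot\nabla\bar\psi\longrightarrow12=\int|\nabla\psi_0|^2.
\]
As $\omega\ge1$, the convergence is strong in $H^1$.

Now take $\chi\in\cK\otimes\mathbb C$. The left side of \eqref{eq:weak} equals
\[
 \int(B-I)\nabla\psi\cdot\nabla\bar\chi+O(\eps^2)=\int(B-I)\nabla\psi_0\cdot\nabla\bar\chi+o(\eps).
\]
In the last integral of \eqref{eq:weak}, derivatives of $\omega$ occur only through $\omega\nabla\omega=\frac12\nabla(\omega^2-1)$. After an integration by parts, that integral is $\int(R_0\psi_0)\bar\chi+o(1)$. By \eqref{eq:multiplier} we may assume that the forms $\int(1+\alpha)\omega^2\phi\phi'$ on $\cK$ converge to a real symmetric matrix $A\ge\frac23I$. Dividing \eqref{eq:weak} by $\eps$ and using \eqref{eq:S}, \eqref{eq:J} and \eqref{eq:multiplier}, we arrive at
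\[
 -S\psi_0=7i\tau_0A\psi_0.
\]
Pairing with $\psi_0$ and taking imaginary parts gives $\tau_0=0$. Then $S\psi_0=0$, although $S$ is invertible and $\|\psi_0\|_{L^2}=1$.
\end{proof}

We now fix a small $\eps$; constants may depend on it. Regard $\alpha_s$ as a function on the link $\Gamma^\eps$ of $C^\eps$. The unit normal in $\Sp^7$ to the Gauss image $\nu(\Gamma^\eps)$ at $\nu(\theta)$ is $\theta$. Thus
\[
 \xi=\cos d\;\nu(\theta)+\sin d\;\theta
\]
defines coordinates $(\theta,d)$ near the Gauss image. Let $\sigma:\R\to[0,1]$ be smooth, with $\sigma=0$ on $(-\infty,1]$ and $\sigma=1$ on $[2,\infty)$. For small $\eta>0$ set
\[
 s_\eta(d)=\sigma\Bigl(\frac{\log|d|}{\log\eta}\Bigr),\qquad
 \Psi_\eta(\theta,d)=\frac12d^2\,\alpha_{s_\eta(d)}(\theta).
\]
This is a smooth even function on $\Sp^7$, supported in $\{|d|\le\eta\}$. For small $\eta$, the functions belonging to different critical cones have disjoint supports, and each vanishes on a fixed neighbourhood of the other Gauss images. Summing over the critical cones, we define
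\begin{equation}\label{eq:norm}
 F^{\eps,\eta}(\xi)=F^\eps(\xi)+|\xi|\sum\Psi_\eta(\xi/|\xi|).
\end{equation}
Both $d\,s_\eta'$ and $d^2s_\eta''$ are $O(1/|\log\eta|)$. Hence, uniformly as $\eta\to0$,
\begin{equation}\label{eq:Psi}
 \nabla\Psi_\eta=d\bigl(\alpha_{s_\eta(d)}\nabla d+o(1)\bigr),\qquad
 \nabla^2\Psi_\eta=\alpha_{s_\eta(d)}\nabla d\otimes\nabla d+o(1).
\end{equation}
By \eqref{eq:alphabounds}, $F^{\eps,\eta}$ is an elliptic norm with $D^2F^{\eps,\eta}\ge\frac12D^2|\cdot|$. Its constants $\lambda,\Lambda$ are independent of $\eta$, and $F^{\eps,\eta}\to F^\eps$ in $C^1(\Sp^7)$. The two norms agree to first order on the Gauss image of $C^\eps$, so this cone is stationary for both.

\begin{lemma}\label{lem:unstable}
For small $\eps$, the cone $C^\eps$ is unstable for $F^{\eps,\eta}$.
\end{lemma}

\begin{proof}
To first order in $v$, the normal of the graph of $v$ over $C^\eps$ is $\nu-(v+v_t)\theta-\nabla v$. Thus $\Psi_\eta$ adds $\iint e^{7t}\alpha_1(v+v_t)^2$ to the second variation, which becomes
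\[
 -\int_\R\int_{\Gamma^\eps}e^{7t}\,v\,J_{\eps,1}v.
\]
Take $v=T^{-1/2}e^{-7t/2}\chi(t/T)$, where $\chi\in C_c^\infty(\R)$ and $\int\chi^2=1$. As $T\to\infty$, the second variation tends to
\[
 \int_{\Gamma^\eps}\Bigl(\frac14+\frac{25}4\alpha_1+O(\eps)\Bigr)\le|\Gamma|\Bigl(\frac14-\frac58+O(\eps)\Bigr)<0.
\]
The $O(\eps)$ terms are uniform, because \eqref{eq:alphabounds} gives $\fint|\alpha_1|\le\frac23$.
\end{proof}

It remains to show that the modification creates no new solutions near $C^\eps$.

\begin{proposition}\label{prop:isolated}
Let $\eta_j\to0$. Suppose that the graphs of $v_j$ over $C^\eps$ are stationary for $F^{\eps,\eta_j}$, and that $\|v_j\|_{C^1(\R\times\Gamma^\eps)}\to0$. Then $v_j=0$ for large $j$.
\end{proposition}

\begin{proof}
The vector area element of the graph of $v$ is $e^{7t}\mathbf n(\theta,v,Dv)$. Here $\mathbf n$ is smooth, is affine in $Dv=(v_t,\nabla v)$, and satisfies
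\[
 \mathbf n=(1+O(v))\nu-(v+v_t)\theta-\nabla v+O(v^2+|v||Dv|).
\]
Stationarity for $F$ means that, for all test functions $\chi$,
\begin{equation}\label{eq:EL}
 \iint e^{7t}\,DF(\mathbf n)\cdot\bigl(\mathbf n_v\chi+\mathbf n_{Dv}D\chi\bigr)=0.
\end{equation}
Subtract the same identity for $v=0$. The bounds on $D^2F^{\eps,\eta_j}$ are uniform in $j$. Hence $v_j$ solves an equation $\dv\mathbf a=\mathbf b$ with
\[
 |\mathbf a|+|\mathbf b|\le C(|v_j|+|Dv_j|),\qquad\mathbf a\cdot Dv_j\ge c|Dv_j|^2-Cv_j^2.
\]
Suppose that $A_j=\sup|v_j|>0$ along a subsequence, and translate in $t$ so that $\sup|v_j(0,\cdot)|\ge A_j/2$. By the Caccioppoli and De Giorgi--Nash estimates, a subsequence of $v_j/A_j$ converges, locally uniformly and weakly in $H^1_{\rm loc}$, to a bounded function $v\ne0$. We may also assume that $s_{\eta_j}(A_j)\to s$.

Let $d_j$ be the coordinate $d$ of $\mathbf n/|\mathbf n|$. Then $d_j/A_j\rightharpoonup-(v+v_t)$ in $L^2_{\rm loc}$. By \eqref{eq:Psi},
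\[
 D(F^{\eps,\eta_j}-F^\eps)(\mathbf n)=d_j\bigl(\alpha_{s_{\eta_j}(d_j)}(\theta)\,\theta+o(1)\bigr).
\]
We claim that
\begin{equation}\label{eq:freeze}
 \bigl(\alpha_{s_{\eta_j}(d_j)}-\alpha_s\bigr)\,d_j/A_j\longrightarrow0\quad\text{in }L^1_{\rm loc}.
\end{equation}
Fix $K>1$. Where $K^{-1}\le|d_j|/A_j\le K$, we have
\[
 |s_{\eta_j}(d_j)-s_{\eta_j}(A_j)|\le C\log K/|\log\eta_j|\longrightarrow0.
\]
On the rest of a compact set, the integral of $|d_j|/A_j$ is at most $C/K$, by the $L^2$ bound. This proves \eqref{eq:freeze}.

Divide the subtracted form of \eqref{eq:EL} by $A_j$ and pass to the limit. The part containing $F^\eps$ gives the weak form of $-J_\eps v$. The remaining part gives $\iint e^{7t}\alpha_s(v+v_t)(\chi+\chi_t)$. Hence $J_{\eps,s}v=0$, contrary to Lemma \ref{lem:liouville}.
\end{proof}

\section{Minimizing Subgraphs}\label{sec:subgraphs}

In this section and the next, $F$ is any elliptic norm on $\R^N$. The argument for the first lemma is taken from \cite[Section 4]{CLL}.

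\begin{lemma}\label{lem:halfspace}
A nontrivial $F$-minimizer $E$ which contains a halfspace is a halfspace.
\end{lemma}

\begin{proof}
Assume $0\in\partial E$. A blow-down $E_\infty$ contains some $H\in\cP$, and $0\in\partial E_\infty$. By the maximum principle of Solomon--White \cite{SW}, an $F$-stationary varifold which lies on one side of a hyperplane and touches it contains that hyperplane in its support. Hence $\partial H\subset\partial E_\infty$, and $|\partial E_\infty|-|\partial H|$ is again a stationary varifold. It vanishes near the regular points of $\partial E_\infty$ on $\partial H$. By the same principle, its support misses $\partial H$. Thus $E_\infty=H$ near $0$, and (R1) applies to $E$.
\end{proof}

\begin{proposition}\label{prop:subgraph}
Under the hypothesis of Theorem \ref{thm:criterion}, let $E$ be a nontrivial $F$-minimizer with $E-se_N\subset E$ for all $s>0$. Then $E$ is a halfspace.
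\end{proposition}

\begin{proof}
Suppose not. We first show that $\nu_N=\nu\cdot e_N$ has a positive lower bound on the regular set. Otherwise there are regular points $x_j$ with $\nu_N(x_j)\to0$. By (R1), we can choose $\rho_j>0$ with $\dd((E-x_j)/\rho_j,\cP)=\delta_*/2$. A subsequence of these sets converges to a monotone minimizer $E'$ which is not a halfspace. By Lemma \ref{lem:known}(ii), $0$ is a regular point of $\partial E'$, and $\nu_N(0)=0$.

The function $\nu_N\ge0$ is a Jacobi field. By the strong maximum principle, it vanishes on the component $\Sigma$ of the regular set containing $0$. The projection of $\Sigma$ to $\R^{N-1}$ has positive $\mathcal H^{N-2}$ measure. By Lemma \ref{lem:known}(iii), some vertical line meets $\Sigma$ and misses the singular set. Its intersection with $\Sigma$ is open and closed in the line, so the whole line lies in $\partial E'$.

As $s\to\infty$, the sets $E'-se_N$ therefore decrease to a nontrivial minimizer $A\times\R\subset E'$. Comparison on long cylinders shows that $A$ minimizes $P_{F(\cdot,0)}$. So $A$ is a halfspace, and Lemma \ref{lem:halfspace} makes $E'$ a halfspace. This is a contradiction.

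Hence $\nu_N\ge c>0$, and $E$ is the subgraph of a globally Lipschitz function. Its derivatives are bounded entire solutions of a uniformly elliptic equation in divergence form. They are constant by the De Giorgi--Nash theorem, so $E$ is a halfspace after all.
\end{proof}

\section{Improvement of Flatness}\label{sec:flat}

The final Liouville argument of \cite{CLL} is specific to $\R^4$. To work in any dimension, we approximate $u$ by almost minimizing sets at an algebraic rate, in the spirit of Armstrong--Smart \cite{AS}. We then use the sliding method of Berestycki--Hamel--Monneau \cite{BHM}.

Put $W(s)=(1-s^2)^2/4$ and $e(u)=\frac12F(Du)^2+W(u)$. Let $g(y)=\tanh(y/\sqrt2)$ and $c_W=\int_{-1}^1\sqrt{2W}$. Throughout this section, $u$ is a global minimizer of $\int e(u)$ with $|u|\le1$. It is uniformly continuous, and the usual comparison gives $\int_{B_R(x)}e(u)\le CR^{N-1}$ for $R\ge1$. The density estimates \cite{CC,PV} state that, for $r\ge r_0$ and either choice of sign,
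\begin{equation}\label{eq:density}
 \pm u(x)\ge-\tfrac34\quad\Longrightarrow\quad|\{\pm u>0\}\cap B_r(x)|\ge cr^N.
\end{equation}

\begin{lemma}\label{lem:approx}
For every ball $B_R$ with $R$ large, there is a set $G$ such that
\[
 |(G\triangle\{u>0\})\cap B_R|\le CR^{N-1/8}
\]
and $P_F(G;B_R)\le P_F(G';B_R)+R^{-9/8}|G\triangle G'|$ whenever $G\triangle G'\Subset B_R$.
\end{lemma}

\begin{proof}
Let $w_0=c_W^{-1}\int_{-1}^u\sqrt{2W}$. Then
\[
 c_WF(Dw_0)\le e(u),\qquad|w_0-\chi_{\{u>0\}}|\le CW(u).
\]
Let $w_1$ minimize
\[
 \int_{B_{2R}}F(Dw)+R^{-9/8}\int|w-w_0|
\]
among $BV$ functions equal to $w_0$ outside $B_R$. Then $0\le w_1\le1$ and $\int_{B_{5R}}|Dw_1|\le CR^{N-1}$.

Let $w$ be a mollification of $w_1$ at scale $R^{3/4}$. Put
\[
 m=F(Dw)+R^{-5/4},\qquad v_s=g\Bigl(\frac{w-s}m\Bigr)\quad(0<s<1).
\]
Since $|D^2w|\le CR^{-3/2}$, we have $|Dm|\le CR^{-1/4}m$. With $y=(w-s)/m$, this gives $F(Dv_s)\le g'(y)(1+CR^{-1/4}|y|)$. Changing variables from $s$ to $y$, we find the pointwise bounds
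\begin{align*}
 \int_0^1e(v_s)\,ds&\le c_W(1+CR^{-1/4})\,m,\\
 \int_0^1|v_s-u|^2\,ds&\le C\bigl(m+|w-w_0|+W(u)\bigr).
\end{align*}
The last expression has integral at most $CR^{N-1/4}$ over $B_{4R}\setminus B_{2R}$.

For $2R<\rho<3R$, interpolate linearly between $v_s$ and $u$ in $B_{\rho+1}\setminus B_\rho$. The minimality of $u$ gives
\[
 \int_{B_\rho}e(u)\le\int_{B_\rho}e(v_s)+C\int_{B_{\rho+1}\setminus B_\rho}\bigl(e(u)+e(v_s)+|v_s-u|^2\bigr).
\]
Average over $s$ and $\rho$, and let $\varphi$ be the average of $\chi_{B_\rho}$. Then $\varphi=1$ on $B_{2R}$ and $|D\varphi|\le1/R$. By Jensen's inequality for the mollification,
\[
 \int\varphi F(Dw_0)\le\int\varphi\,m+CR^{N-5/4}\le\int\varphi F(Dw_1)+CR^{N-5/4}.
\]
The definition of $w_1$ now yields $\int|w_1-w_0|\le CR^{9/8}R^{N-5/4}=CR^{N-1/8}$.

Moreover, $w_1$ minimizes $\int F(D\,\cdot\,)$ in $B_R$ up to $R^{-9/8}$ times the $L^1$ norm of the variation. By the coarea formula, the truncations $\min\{1,k(w_1-s)_+\}$ have the same property. Letting $k\to\infty$, so do the sets $\{w_1>s\}$, as in \cite{BDG}. We take $G=\{w_1>s\}$, with $s$ chosen by Fubini's theorem.
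\end{proof}

\begin{proposition}\label{prop:flat}
If $\{u>0\}/R_k$ converges to a halfspace for some $R_k\to\infty$, then $u$ is one-dimensional.
\end{proposition}

\begin{proof}
Let $T=\{|u|\le\frac34\}$. For $x\in T$ put
\[
 D(x,R)=\min_HR^{-N}|(\{u>0\}\triangle H)\cap B_R(x)|,
\]
where $H$ ranges over all halfspaces. Suppose that $D(x,R)$ is small and $R$ is large. By \eqref{eq:density}, the boundary of an optimal $H$ meets $B_{R/8}(x)$. By the regularity theorem for almost minimizers \cite{DS}, the boundary of the set $G$ of Lemma \ref{lem:approx} is a $C^{1,\beta}$ graph over $\partial H$ in $B_{R/2}(x)$, with small gradient. Its anisotropic mean curvature is at most $R^{-9/8}$ in modulus. Interior estimates bound its rescaled $C^{1,1/2}$ norm by $C(D(x,R)+R^{-1/8})$. Hence, for a fixed small $\vartheta$,
\[
 D(x,\vartheta R)\le C\vartheta^{1/2}D(x,R)+C_\vartheta R^{-1/8}\le\tfrac12D(x,R)+CR^{-1/8}.
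\]
Iterate downwards from $R_k$ and let $k\to\infty$. We obtain $D(x,R)\le CR^{-1/8}$ for all large $R$, uniformly in $x\in T$.

The inner normals of the optimal halfspaces at the scales $R$ and $2R$ differ by at most $CR^{-1/8}$. They therefore converge at this rate to a vector $\nu$, which does not depend on $x$. By \eqref{eq:density}, at points of $B_{R/2}(x)$ farther than $CR^{1-1/(8N)}$ from $\partial H$, we have $u>\frac34$ inside $H$ and $u<-\frac34$ outside $H$. In particular, $x$ lies within that distance of $\partial H$. Thus, for each unit vector $a$ with $a\cdot\nu>0$, there is $s_0$ such that
\begin{equation}\label{eq:far}
 u(x+sa)>\tfrac34,\quad u(x-sa)<-\tfrac34\qquad(x\in T,\ s\ge s_0).
\end{equation}

Put $u^s=u(\cdot+sa)$. The difference $u-u^s$ solves a uniformly elliptic linear equation in divergence form with bounded coefficients. Suppose that $u^s\ge u$ on $T\cup(T-sa)$, and that there is no point with $u>\frac34$ and $u^s<-\frac34$. On $\{u>u^s\}$, both functions then lie in one interval on which $W''\ge\frac12$. So $(u-u^s)_+$ is a bounded subsolution of an equation $\dv(\mathbf A\nabla w)=\frac12w$. Testing with a slowly decaying exponential weight shows that it vanishes.

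By \eqref{eq:far}, these two conditions hold for $s\ge2s_0$; for the second, apply \eqref{eq:far} at a zero of $u$ between the two points. Let $s_*\ge0$ be the least number such that $u^s\ge u$ for all $s\ge s_*$. Suppose that $s_*>0$.

We claim that $u^{s_*}-u$ has a positive lower bound on the $(s_*+1)$-neighbourhood of $T$. Otherwise, by Harnack's inequality, it tends to zero on every ball of fixed radius about some points $x_j\in T$. Then $u(x_j+ks_*a)-u(x_j-ks_*a)\to0$ for every integer $k$, contrary to \eqref{eq:far}.

By the claim and uniform continuity, the two conditions hold for $s$ slightly smaller than $s_*$. This contradiction gives $s_*=0$. Thus $\partial_au\ge0$ whenever $a\cdot\nu>0$, and $u$ depends only on $x\cdot\nu$.
\end{proof}

\section{Proof of the Main Results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We choose the constants in the following order.

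\begin{enumerate}
\item By (R2) and Proposition \ref{prop:local}, choose $\delta_1>0$ with this property for all small $\eps$: an $F^\eps$-minimizer whose dilates all lie within $\delta_1$ of a critical cone is the corresponding cone $C^\eps$.
\item Apply Lemma \ref{lem:orbit} to the map $G_1$ and the function $U$, with the metric $\dd$ on $\cQ_p$. Choose $\kappa<\delta_1/4$ with this property: if $\dd(C_{V_{k+1}},C_{G_1V_k})\le4\kappa$ for all large $k$, then the cones $C_{G_sV_k}$, $0\le s\le1$, eventually lie within $\delta_1/2$ of a single critical cone.
\item Choose $\delta_2<\delta/2$ so that Proposition \ref{prop:slow} holds with $\delta_2$ for this $\kappa$, and so that the closed $\delta_2$-neighbourhoods of the five sets in \eqref{eq:split} are disjoint. We also require $\delta_2\le\delta_*$ for the norms $F^\eps$ with $\eps$ small.
\item Fix $\eps$ so small that all the preceding results apply, that $\|F^\eps-1\|_{C^1}<\delta/2$, and that $|F^\eps-1|\le\eps_1/2$. Here $\eps_1$ is given by Proposition \ref{prop:conical} for $\delta_2$.
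\end{enumerate}

We show that the norm $F^{\eps,\eta}$ of \eqref{eq:norm} has the required property for small $\eta$. Otherwise there are $\eta_j\to0$ and $F^{\eps,\eta_j}$-minimizers $E_j$ which violate it. Translations do not affect the behaviour at large scales, so we may assume $0\in\partial E_j$. By Proposition \ref{prop:conical} and continuity in $t$, the sets $e^{-t}E_j$ lie within $\delta_2$ of one set in \eqref{eq:split} for all $t\ge T_j$. This set is not $\cX$, and we may assume that it is independent of $j$. If $t_j-T_j\to\infty$, then every limit of $e^{-t_j}E_j$ is an $F^\eps$-minimizer whose dilates all lie within $\delta_2$ of the same set.

Suppose first that this set is $\cP$. By (R1), all these limits are halfspaces. Hence
\[
 \lim_{j\to\infty}\limsup_{t\to\infty}\dd(e^{-t}E_j,\cP)=0.
\]
The ellipticity constants of $F^{\eps,\eta_j}$ do not depend on $j$. So (R1) makes $E_j$ a halfspace for large $j$, a contradiction.

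Suppose next that the set is $\cQ_p$. Proposition \ref{prop:slow} applies to all the limits. Thus, for large $j$ and all large $k$, there is $V_k$ such that
\[
 \dd\bigl(e^{-k/\eps-t}E_j,\,C_{G_{\eps t}V_k}\bigr)\le2\kappa\qquad(0\le t\le1/\eps).
\]
By (2), $e^{-t}E_j$ lies within $\delta_1$ of one critical cone for all large $t$. We may take this cone to be independent of $j$. Let $\widehat E_j$ be a blow-down of $E_j$. It is an $F^{\eps,\eta_j}$-minimizer, and all its dilates lie within $\delta_1$ of that cone.

By (1), every sequence of dilates of the $\widehat E_j$ converges to $C^\eps$. By (R2), $\partial\widehat E_j\setminus\{0\}$ is therefore the graph over $C^\eps$ of a function $v_j$ with $\|v_j\|_{C^1(\R\times\Gamma^\eps)}\to0$. Proposition \ref{prop:isolated} gives $\widehat E_j=C^\eps$ for large $j$. But $C^\eps$ is not a minimizer, by Lemma \ref{lem:unstable}. This completes the proof.
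\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
The subgraph of an entire $F$-minimal graph is calibrated by $DF(\nu)$, so it is a minimizer. Thus (i) follows from Proposition \ref{prop:subgraph}.

A solution of \eqref{eq:AC}--\eqref{eq:layer} is a global minimizer, by the calibration of \cite{AAC} and \cite[Section 2]{CLL}, which does not depend on the dimension. By Lemma \ref{lem:approx}, a sequence of the sets $\{u<0\}/R$ with $R\to\infty$ converges to an $F$-minimizer. The limit is monotone, and it is nontrivial by \eqref{eq:density}. By Proposition \ref{prop:subgraph} it is a halfspace, and (ii) follows from Proposition \ref{prop:flat}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nine}]
Let $F$ be given by Theorem \ref{thm:main}. Since $\cX=\varnothing$, all nontrivial global $F$-minimizers are halfspaces. Every blow-up of a local minimizer at a boundary point is therefore a halfspace, and the regularity theorem \cite{SSA} gives (i).

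For (ii), fix an even $\chi\in C_c^\infty((-\frac14,\frac14))$ with $0\le\chi\le1$ and $\chi(0)=1$. For $\xi=(\xi',\xi_9)$ set
\[
 \widetilde F(\xi)=|\xi|+\chi(\xi_9/|\xi|)\bigl(F(\xi')-|\xi'|\bigr).
\]
Then $\widetilde F(\cdot,0)=F$ and $\|\widetilde F-1\|_{C^1(\Sp^8)}\le C\delta$. Let $|\xi|=1$. On the support of the cutoff we have $|\xi'|>\frac34$, so $D^2(F-|\cdot|)(\xi')\ge-\frac23I$. Consequently $D^2\widetilde F\ge(\frac13-C\delta)I$ on $\xi^\perp$. For small $\delta$, $\widetilde F$ is an elliptic norm on $\R^9$, and Theorem \ref{thm:criterion} applies to it.
\end{proof}

\end{document}
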